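\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\size}{\operatorname{size}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sq}{\operatorname{Sq}}

\title{Multi-Parameter Flag Paraproducts: the Full Range of Estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

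\begin{document}

\begin{abstract}
We determine all mixed-norm H\"older estimates, with exponents in $[1,\infty]$, for the class of multi-parameter flag paraproducts attached to a given family of subsets of the input frequencies. With two or more parameters, estimates exist exactly when any two of the subsets are nested or disjoint. In that case the whole expected range holds, $L^\infty$ endpoints included, together with weighted and Hardy space estimates. In particular, the tensor product hypothesis can be removed from the five-linear theorem of Muscalu and Zhai. This answers Muscalu's question on the bi-parameter trilinear flag paraproduct and proves a conjecture of Lu, Pipher and Zhang. In contrast, there are bi-parameter symbols $a(\xi_1,\xi_2)b(\xi_2,\xi_3)$ for which no $L^p$ estimate holds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Motivation}
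A flag paraproduct is a multilinear Fourier multiplier of the form
\begin{equation}\label{Tm}
T_m(f_1,\dots,f_n)(x):=\int_{(\R^d)^n}m(\xi)\prod_{i=1}^n\widehat{f_i}(\xi_i)\,e^{2\pi \mathrm i x\cdot(\xi_1+\dots+\xi_n)}\,d\xi,
\qquad m(\xi)=\prod_{S\in\cF}m_S(\xi_S),
\end{equation}
where $\cF$ is a family of nonempty subsets of $[n]:=\{1,\dots,n\}$ and $\xi_S:=(\xi_i)_{i\in S}$. In the $N$-parameter setting one splits $\R^d=\R^{d_1}\times\dots\times\R^{d_N}$ and writes $x=(x^1,\dots,x^N)$ and $\xi_S^j:=(\xi_i^j)_{i\in S}$. Each factor $m_S$ belongs to the class $\cM(S)$ of symbols that are smooth where $\xi_S^1,\dots,\xi_S^N\ne0$ and for which
\begin{equation}\label{symbol}
\|m_S\|_K:=\max_{|\alpha_1|+\dots+|\alpha_N|\le K}\ \sup_{\xi_S}\ \Big(\prod_{j=1}^N|\xi_S^j|^{|\alpha_j|}\Big)\big|\partial_{\xi_S^1}^{\alpha_1}\cdots\partial_{\xi_S^N}^{\alpha_N}m_S(\xi_S)\big|
\end{equation}
is finite for every $K$. We denote by $\cM(\cF)$ the set of the resulting products $m$.

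For $m=1$ the operator is the pointwise product, so the natural question is which cases of H\"older's inequality hold for all $m\in\cM(\cF)$. The basic example is the bi-parameter trilinear operator $T_{ab}$ on $\R\times\R$, with symbol
\begin{equation}\label{nested}
a(\xi_1,\xi_2)\,b(\xi_1,\xi_2,\xi_3),\qquad a\in\cM(\{1,2\}),\quad b\in\cM(\{1,2,3\}).
\end{equation}
Muscalu and Zhai \cite{MZ} treated it when its first two arguments are tensor products. They proved the five-linear estimate of Brascamp-Lieb type
\begin{equation}\label{five}
\|T_{ab}(f_1\otimes g_1,f_2\otimes g_2,h)\|_{L^r(\R^2)}\lesssim\|f_1\|_{p_1}\|g_1\|_{p_2}\|f_2\|_{q_1}\|g_2\|_{q_2}\|h\|_{L^s(\R^2)}
\end{equation}
for $1<p_j,q_j,s\le\infty$ with $(p_j,q_j)\ne(\infty,\infty)$ and $\frac1{p_j}+\frac1{q_j}+\frac1s=\frac1r$, $j=1,2$. They recorded the case of general functions as an open question of Muscalu.

We answer this question affirmatively, and we settle the corresponding problem for all $n$, $N$ and $\cF$. The answer depends on $\cF$ in a way that has no one-parameter counterpart. Call $\cF$ \emph{laminar} if any two of its members are nested or disjoint. Laminar families satisfy all the expected estimates. If $N\ge2$, the other families satisfy none.

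\subsection{Connection with Other Multilinear Objects}
The family $\cF=\{[n]\}$ gives the Coifman-Meyer multipliers \cite{CM} when $N=1$, and the paraproducts of Muscalu, Pipher, Tao and Thiele \cite{MPTT,MPTT2} when $N\ge2$. Mixed-norm estimates for bi-parameter paraproducts were obtained by Benea and Muscalu \cite{BM}. Li, Martikainen and Vuorinen \cite{LMV} proved estimates with multilinear weights for general multi-parameter singular integrals, and deduced the full mixed-norm range. These operators have no flag singularity.

Flag paraproducts were introduced, for $N=1$, by Muscalu \cite{Mu}. He proved the expected bounds for the symbol
\begin{equation}\label{crossing}
a(\xi_1,\xi_2)\,b(\xi_2,\xi_3),
\end{equation}
and Miyachi and Tomita \cite{MT} developed the trilinear theory on Hardy spaces.

For $N=2$, Lu, Pipher and Zhang \cite{LPZ} reduced the $L^p$ estimates for \eqref{nested} to those for the special symbols $a(\xi_1^2,\xi_2^2)\,b(\xi_1^1,\xi_2^1,\xi_3^1)$, and conjectured that the latter hold. They also obtained weighted versions of \eqref{five} for finite exponents, and proposed the bi-parameter version of \eqref{crossing} as a further problem. Benea and Zhai \cite{BZ} proved multi-parameter flag Leibniz rules of arbitrary complexity and treated symbols of positive order. They list the boundedness of the multi-parameter flag paraproducts themselves, which have order zero, as open. The theorems below prove the conjecture of \cite{LPZ} and show that the bi-parameter version of \eqref{crossing} can be unbounded.

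\subsection{Methodology}
We regard \eqref{Tm} as the restriction to the diagonal of a function on $(\R^d)^n$. If $\cF$ is laminar, this function is built from $f_1,\dots,f_n$ by two operations: taking tensor products, and applying a multiplier $m_S(D)$ in all the variables present. We construct a family of \emph{sizes} that is stable under both. There are two ingredients.
\begin{enumerate}
\item \textbf{Counting large frequencies.} In each parameter we record whether at least $0$, $1$ or $2$ input frequencies are as large as the current scale, and we sum over the scales in $\ell^\infty$, $\ell^2$ or $\ell^1$ accordingly. The counts add under tensor products, which is what H\"older's inequality requires. This extends the hybrid square and maximal functions of \cite{MPTT}.
\item \textbf{Majorization by geometric means.} Square functions are unbounded on spaces with an $L^\infty$ component. We show that their terms are nevertheless bounded by the geometric means, over dyadic rectangles, of a sequence with the correct norm. Geometric means are multiplicative, so each function can be treated separately.
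\end{enumerate}

Several ideas are borrowed. The second ingredient is related to the description of $\dot f^0_{\infty,q}$ by Frazier and Jawerth \cite{FJ}, and its Hahn-Banach proof is in the spirit of the Dor-Verbitsky argument presented by H\"anninen \cite{Ha}. Duality combined with lower square function bounds for $A_\infty$ weights is also the mechanism of \cite{LMV}. Appendix I follows the atomic decomposition of Chang and Fefferman \cite{CF}. In the counterexample, very high frequencies are used to make a multiplier depend on the position, an idea that also underlies the example of Grafakos and Kalton \cite{GK} for the bilinear Marcinkiewicz condition.

\subsection{Structure}
Section \ref{sec:results} states the results and Section \ref{sec:prelim} collects the linear tools. Sizes are defined and estimated in Section \ref{sec:size}. Section \ref{sec:positive} proves the positive results. Sections \ref{sec:counter} and \ref{sec:necessity}, which can be read independently of the rest, prove the negative ones. Two lemmas with standard proofs are postponed to the appendices.

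\section{Main Results}\label{sec:results}
For $\vec p=(p^1,\dots,p^N)$ let $\|\cdot\|_{\vec p}$ be the quasi-norm of $L^{\vec p}:=L^{p^1}_{x^1}(\cdots(L^{p^N}_{x^N}))$. Given $\vec p_1,\dots,\vec p_n$ and $S\subseteq[n]$, define $\vec p_S$ by $1/p_S^j:=\sum_{i\in S}1/p_i^j$. Input functions are always Schwartz functions.

\begin{theorem}\label{main}
Let $1\le p_i^j\le\infty$ for $i\in[n]$, $j\in[N]$, and let $\vec r:=\vec p_{[n]}$. The estimate
\begin{equation}\label{holder}
\|T_m(f_1,\dots,f_n)\|_{\vec r}\le C_m\prod_{i=1}^n\|f_i\|_{\vec p_i}
\end{equation}
holds for every $m\in\cM(\cF)$ if and only if both of the following conditions are satisfied:
\begin{enumerate}[\rm(A)]
\item for every $S\in\cF$ and $j\in[N]$, the exponents $p_i^j$, $i\in S$, are all larger than $1$ and are not all infinite;
\item $N=1$ or $\cF$ is laminar.
\end{enumerate}
In that case one can take $C_m=C\prod_{S\in\cF}\|m_S\|_K$, with $C$ and $K$ independent of the symbols, and no bound on derivatives of higher order is needed.
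\end{theorem}

When (B) fails, a single symbol violates all estimates at once.

\begin{theorem}\label{counter}
Suppose that $N\ge2$ and that $\cF$ is not laminar. There is $m\in\cM(\cF)$ for which \eqref{holder} fails for every choice of $\vec p_1,\dots,\vec p_n,\vec r\in(0,\infty]^N$.
\end{theorem}

For the weighted theorem, put $w_S:=\prod_{i\in S}w_i$ and let $\langle\cdot\rangle_R$ denote the average over $R$. A \emph{rectangle} is a product of $N$ cubes, one in each $\R^{d_j}$.

\begin{theorem}\label{weighted}
Let $\cF$ be laminar, let $1<p_i\le\infty$ be scalar exponents and let $0<w_i<\infty$ almost everywhere. Suppose that for each $S\in\cF$ one has $p_S<\infty$ and
\begin{equation}\label{Ap}
\sup_{R\text{ rectangle}}\ \langle w_S^{p_S}\rangle_R^{1/p_S}\prod_{i\in S}\langle w_i^{-p_i'}\rangle_R^{1/p_i'}<\infty .
\end{equation}
Then $\|T_m(f_1,\dots,f_n)\,w_{[n]}\|_{p_{[n]}}\lesssim\prod_{i=1}^n\|f_iw_i\|_{p_i}$ for every $m\in\cM(\cF)$.
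\end{theorem}

\begin{remark}
Condition \eqref{Ap} is the multilinear Muckenhoupt condition of \cite{LMV}, imposed once for each member of $\cF$. No novelty is claimed for the case $N=1$ of Theorem \ref{main}, which is included for completeness. The factors $m_S$ in Theorem \ref{counter} are not tensor products of one-parameter symbols, and we do not decide whether \eqref{holder} holds in that smaller class when $\cF$ is not laminar.
\end{remark}

\subsection{Estimates on Admissible Spaces}
The positive statements come from one theorem. For a function $0<w<\infty$ let $X=L^{\vec p}_w$ be the space with quasi-norm $\|f\|_X:=\|fw\|_{\vec p}$. If all $p^j\ge1$, we put $X':=L^{\vec p\,'}_{1/w}$. The classes $A_q$ are defined with respect to rectangles; see Section \ref{sec:term}.

\begin{definition}\label{def:adm}
The space $X=L^{\vec p}_w$ is \emph{admissible} if $0<p^j<\infty$ for all $j$, if $X$ contains the indicator function of every rectangle, and if there are $\rho>0$, $1<q<\infty$ and a set $\mathcal W$ of weights with $\sup_{v\in\mathcal W}[v]_{A_q}<\infty$ such that
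\[
\|f\|_X\simeq\sup_{v\in\mathcal W}\Big(\int|f|^\rho v\Big)^{1/\rho}\qquad\text{for all measurable }f.
\]
\end{definition}

\begin{lemma}\label{lem:adm}
Let $0<p^j<\infty$ for all $j$. Then $L^{\vec p}_w$ is admissible in each of the following cases:
\begin{enumerate}[\rm(i)]
\item $\vec p=(p,\dots,p)$ and $w^p\in A_\infty$;
\item $w=u_1\otimes\dots\otimes u_N$ with $u_j^{p^j}\in A_\infty(\R^{d_j})$, for instance $w=1$.
\end{enumerate}
\end{lemma}

The proof is in Appendix II. Let $(\Delta_l)_{l\in\Z^N}$ be a smooth $N$-parameter Littlewood-Paley decomposition, and let $\Sq f:=(\sum_l|\Delta_lf|^2)^{1/2}$.

\begin{theorem}\label{general}
Let $\cF$ be laminar and let $X_i=L^{\vec p_i}_{w_i}$, $i\in[n]$. Suppose that $X_S:=L^{\vec p_S}_{w_S}$ is admissible for every $S\in\cF$. For each $i\in\bigcup_{S\in\cF}S$, assume one of the following and define $A_i$ accordingly:
\begin{enumerate}[\rm(a)]
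\item $1<p_i^j\le\infty$ for all $j$, the space $X_i'$ is admissible, and $A_i:=\|f_i\|_{X_i}$;
\item $X_i$ is admissible, and $A_i:=\|\Sq f_i\|_{X_i}$.
\end{enumerate}
For the remaining $i$ put $A_i:=\|f_i\|_{X_i}$. Then there is $K$ such that
\[
\|T_m(f_1,\dots,f_n)\|_{X_{[n]}}\lesssim\prod_{S\in\cF}\|m_S\|_K\prod_{i=1}^nA_i .
\]
\end{theorem}

Alternative (b) allows any of the inputs to be measured in a product Hardy space $H^p$, $0<p\le1$.

\subsection{Application - Estimates of Brascamp-Lieb Type}
For $\cF=\{\{1,2\},\{1,2,3\}\}$, Theorem \ref{main} reads as follows.

\begin{corollary}\label{cor:tri}
For $j=1,2$ let $1<p_j,q_j,s_j\le\infty$, $(p_j,q_j)\ne(\infty,\infty)$ and $\frac1{r_j}=\frac1{p_j}+\frac1{q_j}+\frac1{s_j}$. Then
\[
T_{ab}:\ L^{p_1}_x(L^{p_2}_y)\times L^{q_1}_x(L^{q_2}_y)\times L^{s_1}_x(L^{s_2}_y)\longrightarrow L^{r_1}_x(L^{r_2}_y).
\]
No other exponents $p_j,q_j,s_j\in[1,\infty]$ have this property for all symbols \eqref{nested}.
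\end{corollary}

Estimate \eqref{five} is the case in which $s_1=s_2$, $r_1=r_2$ and the first two inputs are tensor products. The $L^\infty$ endpoints also allow inputs that are defined on coordinate subspaces. Let $E_i\subseteq[N]$ be nonempty, let $g_i$ be a function of the variables $x^j$, $j\in E_i$, and put
\[
V:=\{\xi:\ \xi_i^j=0\text{ whenever }j\notin E_i\},\qquad
T_m^V(g_1,\dots,g_n)(x):=\int_Vm(\xi)\prod_{i=1}^n\widehat{g_i}(\xi_i)\,e^{2\pi\mathrm i x\cdot(\xi_1+\dots+\xi_n)}d\xi .
\]

\begin{corollary}
Let $\cF$ be laminar, $m\in\cM(\cF)$ and $1<p_i\le\infty$. Suppose that for every $j\in[N]$ and $S\in\cF$,
\[
\sum_{i:\,j\in E_i}\frac1{p_i}=\frac1r\qquad\text{and}\qquad\sum_{i\in S:\,j\in E_i}\frac1{p_i}>0 .
\]
Then $\|T^V_m(g_1,\dots,g_n)\|_{L^r(\R^d)}\lesssim\prod_i\|g_i\|_{p_i}$.
\end{corollary}

\begin{proof}
Let $p_i^j:=p_i$ for $j\in E_i$ and $p_i^j:=\infty$ otherwise. Apply Theorem \ref{main} to $f_i:=g_i\prod_{j\notin E_i}e^{-\delta|x^j|^2}$, noting that $\|f_i\|_{\vec p_i}\le\|g_i\|_{p_i}$. The symbol $m$ is bounded and is continuous at almost every point of $V$. Hence $T_m(f_1,\dots,f_n)\to T_m^V(g_1,\dots,g_n)$ pointwise as $\delta\to0$, and Fatou's lemma applies.
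\end{proof}

For $m=1$ this family of inequalities includes the Loomis-Whitney inequality in every dimension $d\ge3$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Terminology}\label{sec:term}
We write $e(t):=e^{2\pi\mathrm it}$. For $k\in\Z^N$ put $2^kx:=(2^{k_1}x^1,\dots,2^{k_N}x^N)$; on $(\R^d)^S$ this dilation acts on each copy of $\R^d$. Inequalities between vectors are meant componentwise, and $k_P:=(k_j)_{j\in P}$ for $P\subseteq[N]$. The dyadic rectangles with side lengths $2^{-k_1},\dots,2^{-k_N}$ form the collection $\cD_k$.

For $1<q<\infty$, a weight $v$ is in $A_q$ if $[v]_{A_q}:=\sup_R\langle v\rangle_R\langle v^{1-q'}\rangle_R^{q-1}<\infty$, where $R$ runs over all rectangles. We put $A_\infty:=\bigcup_qA_q$, and $L^p(v)$ refers to the measure $v\,dx$. If some of the variables $x^j$ are frozen, almost every resulting slice of $v$ is in $A_q$ with constant at most $[v]_{A_q}$. In all inequalities on $L^p(v)$, the constants depend on $v$ only through an upper bound for $[v]_{A_q}$.

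\begin{definition}
For a family of pairs $(f,g)$ of nonnegative functions, we write $f\preceq g$ if $\|f\|_{L^p(v)}\lesssim\|g\|_{L^p(v)}$ for all $0<p<\infty$, $1<q<\infty$ and $v\in A_q$, uniformly over the family.
\end{definition}

\subsection{Useful Operators - Definitions and Theorems}
Let $M^j$ be the uncentered maximal operator over cubes in the variable $x^j$. Put $M:=M^1\cdots M^N$ and $M_\epsilon f:=(M|f|^\epsilon)^{1/\epsilon}$. Note that $Mf\ge\langle|f|\rangle_R$ on any rectangle $R$. For a function $\psi^j$ on $\R^{d_j}$ and $l\in\Z$, let $\psi^j_l(z):=2^{ld_j}\psi^j(2^lz)$. For $l\in\Z^N$, the notation $\psi_l^P*u$ means convolution with $\bigotimes_{j\in P}\psi^j_{l_j}$ in the variables $x^j$, $j\in P$.

\begin{theorem}\label{classical}
\noindent
\begin{enumerate}[\rm(1)]
\item If a family of pairs satisfies $\|f\|_{L^q(v)}\lesssim\|g\|_{L^q(v)}$ for one $q\in(1,\infty)$ and all $v\in A_q$, then it does so for every $q\in(1,\infty)$ and $v\in A_q$.
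\item $M$ is bounded on $L^q(v;\ell^s(\ell^t))$ for $1<q,s,t<\infty$ and $v\in A_q$.
\item If the functions $\psi^j\in C_c^\infty(\R^{d_j})$ have mean zero, then for $P\subseteq[N]$, $1<q<\infty$ and $v\in A_q$,
\[
\Big\|\Big(\sum_{l_{P^c}}\Big|\sum_{l_P}\psi_l^P*u_l\Big|^2\Big)^{1/2}\Big\|_{L^q(v)}\lesssim\Big\|\Big(\sum_{l\in\Z^N}|u_l|^2\Big)^{1/2}\Big\|_{L^q(v)}.
\]
\item If $h$ is bounded and $\supp\widehat h\subseteq2^k\Gamma$ with $\Gamma$ compact, then for every $\epsilon>0$,
\[
|h(x+2^{-k}y)|\lesssim_{\Gamma,\epsilon}\prod_{j=1}^N(1+|y^j|)^{d/\epsilon}\,M_\epsilon h(x).
\]
\end{enumerate}
\end{theorem}

Part (1) is Rubio de Francia's extrapolation theorem for the basis of rectangles \cite[Chapter 3]{CMP}. Parts (2)-(4) are the inequalities of Fefferman-Stein, Littlewood-Paley and Peetre. They follow from the one-parameter versions \cite{GR,Tr} by iteration, Fubini's theorem and (1).

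\begin{definition}
Let $\mathcal P$ be the class of nonnegative functions having some locally integrable positive power. For $f\in\mathcal P$ and $k\in\Z^N$, the \emph{geometric mean} of $f$ at scale $k$ is
\[
G_kf:=\sum_{R\in\cD_k}\exp\big(\langle\log f\rangle_R\big)\,\chi_R .
\]
\end{definition}

The class $\mathcal P$ is closed under sums and products. It contains $|f|$ whenever $f\in L^p(v)$ with $v\in A_\infty$, and hence whenever $f$ lies in an admissible space. The operators $G_k$ are monotone and positively homogeneous, and
\begin{equation}\label{geom}
G_k(fg)=G_kf\cdot G_kg,\qquad G_kf+G_kg\le G_k(f+g),\qquad G_kf\le M_\epsilon f\quad(\epsilon>0).
\end{equation}
Both inequalities are Jensen's inequality; for the first, apply it to $f/(f+g)$ and $g/(f+g)$.

\begin{lemma}\label{lem:prec}
\noindent
\begin{enumerate}[\rm(1)]
\item To prove $f\preceq g$, it suffices to check the definition for one value of $p$.
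\item If $f_t\preceq g_t$ uniformly in $t$, then $\|(f_t)\|_{\ell^s}\preceq\|(g_t)\|_{\ell^s}$ for $0<s<\infty$.
\item $\sup_kG_kf\preceq f$.
\item Let $X$ be admissible. Then $f\preceq g$ implies $\|f\|_X\lesssim\|g\|_X$. Moreover, there is $\epsilon=\epsilon(X)>0$ such that $M_\epsilon$ is bounded on $X(\ell^2(\ell^1))$ and $\|\sum_tf_t\|_X^\epsilon\lesssim\sum_t\|f_t\|_X^\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the $A_\infty$ extrapolation theorem of \cite{CMP}. Indeed, suppose that the exponent $p_0$ is known, and apply Theorem \ref{classical}(1) to the pairs $(f^{p_0/t},g^{p_0/t})$. This passes from the exponent $t$ to $tp/p_0$, which exceeds any given $q$ when $t$ is large. Part (2) is obvious for $p=s$, so it follows from (1). For (3), use \eqref{geom} with $\epsilon=p/q$. Part (4) follows from Definition \ref{def:adm} and Theorem \ref{classical}(2), with any $\epsilon<\min(1,\rho/q)$.
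\end{proof}

The last tool is a form of the inequality between maximal and square functions in product Hardy spaces. It is proved in Appendix I.

\begin{lemma}[Partial Sums]\label{lem:partial}
Let $P\subseteq[N]$, and let $\Gamma_j\subseteq\R^{d_j}\setminus\{0\}$ be compact for $j\in P$. Let $(h_l)_{l\in\Z^P}$ be functions on $\R^d$ with $\sum_l\|\widehat{h_l}\|_1<\infty$, such that $\xi^j\in2^{l_j}\Gamma_j$ for all $\xi\in\supp\widehat{h_l}$ and $j\in P$. Then
\[
\sup_{k\in\Z^P}\Big|\sum_{l\le k}h_l\Big|\ \preceq\ \Big(\sum_{l}|h_l|^2\Big)^{1/2}.
\]
\end{lemma}

\section{Cutoffs and Sizes}\label{sec:size}
Throughout this section $S\subseteq[n]$ is nonempty and $F$ is a function on $(\R^d)^S$ with $\widehat F\in L^1$. For $x\in\R^d$ we write $\bar x:=(x,\dots,x)\in(\R^d)^S$. The Fourier multiplier with symbol $\sigma$ is denoted by $\sigma(D)$.

\begin{definition}
For $t\in\{0,1,2\}$ let $U^j_t(S)$ be the open set of those $(\zeta_i)_{i\in S}\in(\R^{d_j})^S$ for which at least $t$ of the vectors $\zeta_i$ are nonzero. A \emph{cutoff on $S$ of type} $\tau\in\{0,1,2\}^N$ is a function
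\[
\theta(\xi_S)=\prod_{j=1}^N\theta_j(\xi_S^j),\qquad\theta_j\in C_c^\infty\big(U^j_{\tau_j}(S)\big).
\]
The type is regarded as part of the data. For a sequence $a=(a_k)_{k\in\Z^N}$ put
\[
\|a\|_\tau:=\sum_{k_j:\ \tau_j=2}\Big(\sum_{k_j:\ \tau_j=1}\ \sup_{k_j:\ \tau_j=0}|a_k|^2\Big)^{1/2}.
\]
For a sequence of functions, $\|a\|_{X,\tau}:=\big\|\,\|(a_k(\cdot))_k\|_\tau\big\|_X$.
\end{definition}

\begin{definition}
For $y\in(\R^d)^S$ let $\omega(y):=\prod_{i\in S}\prod_{j=1}^N(1+|y_i^j|)$. For a bounded symbol $\sigma$ and $L\ge0$, define the Peetre maximal function
\[
\sigma^*_{k,L}F(x):=\sup_{y\in(\R^d)^S}\omega(y)^{-L}\,\big|\sigma(2^{-k}D)F(\bar x+2^{-k}y)\big|,\qquad x\in\R^d.
\]
If $\theta$ is a cutoff of type $\tau$ and $X=L^{\vec p}_w$, with infinite exponents allowed, put
\[
\size_X^L(F,\theta):=\inf\big\{\|\gamma\|_{X,\tau}:\ \gamma_k\in\mathcal P\text{ and }\theta^*_{k,L}F\le G_k\gamma_k\text{ for all }k\in\Z^N\big\}.
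\]
\end{definition}

Sizes are nonincreasing in $L$. In this section, implicit constants and auxiliary cutoffs may depend on the spaces, on $L$ and on the given cutoff. They never depend on the functions or on the symbol $m$.

\subsection{Useful Facts about Sizes}
We begin with four elementary properties.

\begin{lemma}\label{lem:basic}
Let $\theta$ be a cutoff of type $\tau$.
\begin{enumerate}[\rm(1)]
\item If $x,x'\in R\in\cD_k$, then $\theta^*_{k,L}F(x)\lesssim\theta^*_{k,L}F(x')$.
\item There is $K\ge1$, depending only on $L$ and the dimensions, such that $\sigma^*_{k,L}F\lesssim\|\sigma\|_{C^K}\,\theta^*_{k,L}F$ whenever $\theta=1$ on $\supp\sigma$.
\item If $\tau=\tau'+\tau''$ with $\tau',\tau''\in\{0,1,2\}^N$, then $\|ab\|_\tau\le\|a\|_{\tau'}\|b\|_{\tau''}$.
\item If $X$ is admissible, then $\size_X^L(F,\theta)\simeq\|(\theta^*_{k,L}F)_k\|_{X,\tau}$.
\end{enumerate}
\end{lemma}

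\begin{proof}
Part (1) follows from $\omega(y+z)\le\omega(y)\omega(z)$. In (2) we have $\sigma=\sigma\theta$, so the same inequality gives $\sigma^*_{k,L}F\le\|\omega^L\check\sigma\|_1\,\theta^*_{k,L}F$. Integration by parts bounds the first factor by $C\|\sigma\|_{C^K}$.

In $\|\cdot\|_\tau$ the index $k_j$ carries the exponent $2/\tau_j$. H\"older's inequality, applied one index at a time, bounds $\|ab\|_\tau$ by the product of two iterated norms with exponents $2/\tau'_j$ and $2/\tau''_j$, taken in some order. By Minkowski's inequality, an iterated norm is largest when the larger exponents are placed inside. This proves (3).

By (1), the sequence $\gamma_k=C\theta^*_{k,L}F$ is allowed in the definition of size, which gives one half of (4). Conversely, suppose that $\theta^*_{k,L}F\le G_k\gamma_k$ and $\|\gamma\|_{X,\tau}<\infty$. Let $Z:=\{j:\tau_j=0\}$. For fixed $k_{Z^c}$, Lemma \ref{lem:prec}(3) gives
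\[
\sup_{k_Z}\theta^*_{k,L}F\le\sup_{l\in\Z^N}G_l\big(\sup_{k_Z}\gamma_k\big)\preceq\sup_{k_Z}\gamma_k .
\]
Now apply Lemma \ref{lem:prec}(2) twice, and then Lemma \ref{lem:prec}(4).
\end{proof}

The next three propositions correspond to the two operations that build a laminar flag paraproduct, and to its inputs. They are proved in the rest of the section.

\begin{proposition}[Tensor Products]\label{prop:tensor}
Let $S$ be the disjoint union of $S'$ and $S''$, and let $F'$ and $F''$ be functions on $(\R^d)^{S'}$ and $(\R^d)^{S''}$. Let $X,Y_1,Y_2$ be spaces of the form $L^{\vec p}_w$ such that $\|fg\|_X\le\|f\|_{Y_1}\|g\|_{Y_2}$. For each cutoff $\theta$ on $S$ there are finitely many pairs $(\theta',\theta'')$ of cutoffs on $S'$ and $S''$ such that
\[
\size_X^L(F'\otimes F'',\theta)\lesssim\sum_{(\theta',\theta'')}\size_{Y_1}^L(F',\theta')\,\size_{Y_2}^L(F'',\theta'').
\]
\end{proposition}

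\begin{proposition}[Multipliers]\label{prop:mult}
Let $X$ be admissible and $L\ge0$. There are $K$ and $L'$ with the following property. For each cutoff $\theta$ on $S$ there are finitely many cutoffs $\theta'$ on $S$, with types in $\{1,2\}^N$, such that for all $m\in\cM(S)$,
\[
\size_X^{L'}(m(D)F,\theta)\lesssim\|m\|_K\sum_{\theta'}\size_X^L(F,\theta').
\]
\end{proposition}

\begin{proposition}[Single Functions]\label{prop:leaf}
Let $S$ have one element, let $f$ be a Schwartz function on $\R^d$ and let $X=L^{\vec p}_w$. For $L$ large enough in terms of $X$, and for every cutoff $\theta$, the following hold.
\begin{enumerate}[\rm(a)]
\item If $1<p^j\le\infty$ for all $j$ and $X'$ is admissible, then $\size_X^L(f,\theta)\lesssim\|f\|_X$.
\item If $X$ is admissible, then $\size_X^L(f,\theta)\lesssim\|\Sq f\|_X$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:tensor}}
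Let $\tau$ be the type of $\theta$. The open sets $U^j_{t'}(S')\times U^j_{t''}(S'')$ with $t'+t''=\tau_j$ cover $U^j_{\tau_j}(S)$. A partition of unity in each parameter therefore writes $\theta$ as a finite sum of smooth functions $\sigma$ with the following property: there are cutoffs $\theta'$ on $S'$ and $\theta''$ on $S''$, whose types satisfy $\tau'+\tau''=\tau$, such that $\theta'\otimes\theta''=1$ on $\supp\sigma$. Since $\omega$ is a product over $i$, Lemma \ref{lem:basic}(2) gives
\[
\theta^*_{k,L}(F'\otimes F'')\lesssim\sum_{(\theta',\theta'')}(\theta')^*_{k,L}F'\cdot(\theta'')^*_{k,L}F''.
\]
For each pair, let $\gamma'$ and $\gamma''$ be sequences allowed in the definitions of the two sizes. By \eqref{geom}, the sum on the right is at most $G_k\gamma_k$, where $\gamma_k:=\sum_{(\theta',\theta'')}\gamma'_k\gamma''_k$. By Lemma \ref{lem:basic}(3),
\[
\|\gamma\|_{X,\tau}\lesssim\sum_{(\theta',\theta'')}\|\gamma'\|_{Y_1,\tau'}\|\gamma''\|_{Y_2,\tau''}.
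\]
It remains to take infima. \qed

\subsection{Proof of Proposition \ref{prop:mult}}
Let $\tau$ be the type of $\theta$, let $Z:=\{j:\tau_j=0\}$, and let $H:=m(D)F$. Take $K$ from Lemma \ref{lem:basic}(2) and $\epsilon=\epsilon(X)$ from Lemma \ref{lem:prec}(4). By Lemma \ref{lem:basic}(4), we have to estimate $\|(\theta^*_{k,L'}H)_k\|_{X,\tau}$.

\subsubsection{Removal of the supremum}
Choose an open cube of side $B$ containing $\supp\theta$, and a smooth function $\varphi$, compactly supported in the cube, with $\varphi=1$ on $\supp\theta$. Expanding $\varphi(\xi)e(y\cdot\xi)$ in a Fourier series on the cube, we obtain
\[
\theta(\xi)e(y\cdot\xi)=B^{-|S|d}\sum_{\nu\in B^{-1}\Z^{|S|d}}\check\varphi(y-\nu)\,\sigma^\nu(\xi),\qquad\sigma^\nu(\xi):=\theta(\xi)e(\nu\cdot\xi).
\]
Since $\omega(y)^{-L'}|\check\varphi(y-\nu)|\lesssim\omega(\nu)^{-L'}$, it follows that
\[
\theta^*_{k,L'}H(x)\lesssim\sum_\nu\omega(\nu)^{-L'}\big|\sigma^\nu(2^{-k}D)H(\bar x)\big|.
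\]
Fix $L'$ so large that $\sum_\nu\omega(\nu)^{(K-L')\epsilon}<\infty$; this condition does not depend on $B$. It now suffices to find cutoffs $\theta'$, independent of $\nu$, such that
\begin{equation}\label{goal}
\Big\|\big(\sigma^\nu(2^{-k}D)H(\bar x)\big)_k\Big\|_{X,\tau}\lesssim\omega(\nu)^K\|m\|_K\sum_{\theta'}\size^L_X(F,\theta').
\end{equation}
Fix $\nu$ and write $\sigma^\nu=\bigotimes_j\sigma_j$. Then $\|\sigma_j\|_{C^K}\lesssim(1+|\nu^j|)^K$ and $\sigma_j(0)=\theta_j(0)$.

\subsubsection{Decomposition in the parameters of type zero}
Let $j\in Z$. If exactly one of the vectors $\zeta_i$ is nonzero, then their sum is nonzero. Hence $U_1^j(S)$ is the union of the open sets $\{\sum_i\zeta_i\ne0\}$ and $U_2^j(S)$. Splitting a Littlewood-Paley function accordingly, we find
\[
\lambda_j\in C_c^\infty\Big(\Big\{\sum_i\zeta_i\ne0\Big\}\Big),\qquad\mu_j\in C_c^\infty\big(U_2^j(S)\big),\qquad\sum_{l\in\Z}(\lambda_j+\mu_j)(2^{-l}\zeta)=1\quad(\zeta\ne0).
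\]
For $u\in\Z$ define
\[
\delta_{j,u}(\zeta):=\big(\sigma_j(2^{-u}\zeta)-\sigma_j(0)\chi_{\{u\ge0\}}\big)\,(\lambda_j+\mu_j)(\zeta).
\]
These functions are supported in a fixed compact subset of $U_1^j(S)$. They vanish for $u<-u_0$, where $u_0$ does not depend on $\nu$. By the mean value theorem and the chain rule,
\begin{equation}\label{error}
\|\delta_{j,u}\|_{C^K}\lesssim2^{-u}(1+|\nu^j|)^K .
\end{equation}
For $k\in\Z$ and $\zeta\ne0$ we have the identity
\begin{equation}\label{split}
\sigma_j(2^{-k}\zeta)=\sigma_j(0)\sum_{l\le k}\lambda_j(2^{-l}\zeta)+\sigma_j(0)\sum_{l\le k}\mu_j(2^{-l}\zeta)+\sum_{u\ge-u_0}\delta_{j,u}(2^{-(k-u)}\zeta).
\end{equation}
The terms of each series are uniformly bounded and have boundedly overlapping supports. So they may be integrated one by one against $\widehat H\in L^1$.

Multiply the identities \eqref{split} over $j\in Z$. The resulting terms are indexed by a partition $Z=Z_1\cup Z_2\cup Z_3$, which records the choice of the first, second or third series, and by $u=(u_j)_{j\in Z_3}$. Fix these data, and define a cutoff $\vartheta=\bigotimes_j\vartheta_j$ of type $\tau'\in\{1,2\}^N$ by the following table.
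\[
\begin{array}{c|cccc}
 & j\in Z_1& j\in Z_2& j\in Z_3& j\notin Z\\ \hline
\vartheta_j&\lambda_j&\mu_j&\delta_{j,u_j}&\sigma_j\\
\tau'_j&1&2&1&\tau_j
\end{array}
\]
For $l\in\Z^N$ put $h_l(x):=\vartheta(2^{-l}D)H(\bar x)$. Up to the bounded factor $\prod_{j\in Z_1\cup Z_2}\theta_j(0)$, the corresponding term of $\sigma^\nu(2^{-k}D)H(\bar x)$ is
\[
t_k:=\sum_{l_{Z_2}\le k_{Z_2}}\ \sum_{l_{Z_1}\le k_{Z_1}}h_l,\qquad\text{where }l_{Z_3}=k_{Z_3}-u\text{ and }l_{Z^c}=k_{Z^c}.
\]

\subsubsection{Estimate for one term}
For $l'=(l_j)_{j\notin Z_1}$ let $h^\sharp_{l'}:=\sup_{k_{Z_1}}\big|\sum_{l_{Z_1}\le k_{Z_1}}h_l\big|$. Then, with $l_{Z^c}=k_{Z^c}$,
\[
\sup_{k_Z}|t_k|\le\sum_{l_{Z_2}}\Big(\sum_{l_{Z_3}}(h^\sharp_{l'})^2\Big)^{1/2}.
\]
Take the remaining norms in $\|\cdot\|_\tau$, and move the sum over $l_{Z_2}$ outside by Minkowski's inequality. This gives
\begin{equation}\label{mink}
\|t\|_\tau\le\sum_{l_j:\ \tau'_j=2}\Big(\sum_{l_j:\ \tau'_j=1,\ j\notin Z_1}(h^\sharp_{l'})^2\Big)^{1/2}.
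\end{equation}
Restriction to the diagonal sends the frequency $\xi_S$ to $\sum_i\xi_i$ and does not increase the $L^1$ norm of the Fourier transform. So for fixed $l'$ the functions $h_l$ satisfy the hypotheses of Lemma \ref{lem:partial}, with $P=Z_1$ and $\Gamma_j=\{\sum_i\zeta_i:\zeta\in\supp\lambda_j\}$. Hence $h^\sharp_{l'}\preceq(\sum_{l_{Z_1}}|h_l|^2)^{1/2}$, uniformly in $l'$, $u$ and $\nu$. By \eqref{mink} and Lemma \ref{lem:prec}(2),(4),
\[
\|t\|_{X,\tau}\lesssim\|h\|_{X,\tau'}.
\]

Choose a cutoff $\theta'$ of type $\tau'$, independent of $u$ and $\nu$, which equals $1$ on $\supp\vartheta$. Since all $\tau'_j\ge1$, we have $|\xi_S^j|\simeq1$ on $\supp\theta'$ for every $j$. By \eqref{symbol} and \eqref{error},
\[
\|\vartheta\cdot m(2^l\,\cdot)\|_{C^K}\lesssim c:=\omega(\nu)^K\|m\|_K\prod_{j\in Z_3}2^{-u_j}
\]
uniformly in $l$. As $h_l(x)=[\vartheta\cdot m(2^l\,\cdot)](2^{-l}D)F(\bar x)$, Lemma \ref{lem:basic}(2) yields $|h_l|\lesssim c\,(\theta')^*_{l,L}F$. By Lemma \ref{lem:basic}(4) we conclude that $\|t\|_{X,\tau}\lesssim c\,\size_X^L(F,\theta')$. The $\epsilon$-th powers of these bounds are summable over $u_j\ge-u_0$, and there are finitely many partitions of $Z$. This proves \eqref{goal}. \qed

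\subsection{Proof of Proposition \ref{prop:leaf}}
Since $S$ has one element, $U_2^j(S)$ is empty. So we may assume that the type $\tau$ of $\theta$ lies in $\{0,1\}^N$.

We start with (b). By Proposition \ref{prop:mult} with $m=1$, it is enough to treat $\tau=(1,\dots,1)$, at the price of increasing $L$. In that case $\theta(2^{-k}D)f=\sum_{|l-k|\le C}\theta(2^{-k}D)\Delta_lf$. If $\epsilon=\epsilon(X)$ and $L\ge d/\epsilon$, Theorem \ref{classical}(4) gives $\theta^*_{k,L}f\lesssim\sum_{|l-k|\le C}M_\epsilon(\Delta_lf)$. Now (b) follows from Lemma \ref{lem:prec}(4) and Lemma \ref{lem:basic}(4).

For (a), let $P:=\{j:\tau_j=1\}$, $\epsilon:=\epsilon(X')$ and $L\ge d/\epsilon$. Let $E$ be the real Banach space of sequences $g=(g_k)_{k\in\Z^N}$ of functions with
\[
\|g\|_E:=\Big\|\Big(\sum_{k_P}\Big(\sum_{k_{P^c}}|g_k|\Big)^2\Big)^{1/2}\Big\|_{X'}<\infty .
\]
Up to multiplication by the weight, $E$ is a mixed-norm space whose exponents all lie in $[1,\infty)$. By the duality theorem of Benedek and Panzone \cite{BP}, every bounded functional on $E$ has the form $g\mapsto\sum_k\int\gamma_kg_k$, and its norm is $\|\gamma\|_{X,\tau}$.

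For $R\in\cD_k$ with center $x_R$, put $c_R:=\theta^*_{k,L}f(x_R)$. Let $c_k:=\sum_{R\in\cD_k}c_R\chi_R$.

\subsubsection{A dual estimate}
We claim that for nonnegative step functions $b_k=\sum_{R\in\cD_k}b_R\chi_R$,
\begin{equation}\label{dual}
\sum_k\int c_kb_k\lesssim\|f\|_X\|b\|_E .
\end{equation}
By monotone convergence we may assume that only finitely many $b_R$ are nonzero. For $R\in\cD_k$ choose $y_R\in\R^d$ and a unimodular number $z_R$ such that
\[
|R|\,c_R\le2\int f\phi_R,\qquad\text{where }\phi_R(x):=z_R\,\omega(y_R)^{-L}\,\check\theta\big(2^k(x_R-x)+y_R\big).
\]
Then $|\phi_R(x)|\lesssim\omega(2^k(x-x_R))^{-L}\lesssim M_\epsilon\chi_R(x)$. Put $h_{k_P}:=\sum_{k_{P^c}}\sum_{R\in\cD_k}b_R\phi_R$. These functions satisfy the hypotheses of Lemma \ref{lem:partial} with $\Gamma_j=-\supp\theta_j$. By that lemma and Lemma \ref{lem:prec}(4),
\[
\Big\|\sum_Rb_R\phi_R\Big\|_{X'}\lesssim\Big\|\Big(\sum_{k_P}|h_{k_P}|^2\Big)^{1/2}\Big\|_{X'}
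\lesssim\Big\|\Big(\sum_{k_P}\Big(\sum_{k_{P^c}}\sum_{R\in\cD_k}M_\epsilon(b_R\chi_R)\Big)^2\Big)^{1/2}\Big\|_{X'}\lesssim\|b\|_E .
\]
H\"older's inequality now gives \eqref{dual}.

\subsubsection{Construction of the majorant}
For $g\in E$ with $g\ge0$ define $\Phi(g):=\sum_k\int c_k\,G_kg_k$. Lemma \ref{lem:prec}(2)-(4) shows that $\|(G_kg_k)_k\|_E\lesssim\|g\|_E$. Hence, by \eqref{dual},
\[
\Phi(g)\le A\|g\|_E\qquad\text{with }A\lesssim\|f\|_X .
\]
The functional $\Phi$ is positively homogeneous, and it is superadditive by \eqref{geom}. Therefore
\[
\pi(h):=\inf_{g\in E,\ g\ge0}\big(A\|h+g\|_E-\Phi(g)\big)
\]
is a sublinear functional on $E$, and $|\pi(h)|\le A\|h\|_E$. By the Hahn-Banach theorem there is a linear functional $\Lambda\le\pi$. It has norm at most $A$, and $\Lambda(-g)\le\pi(-g)\le-\Phi(g)$ for $g\ge0$. Thus $\Lambda$ is represented by a sequence $\gamma$ such that
\begin{equation}\label{HB}
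\|\gamma\|_{X,\tau}\le A,\qquad\sum_k\int\gamma_kg_k\ge\sum_k\int c_k\,G_kg_k\quad\text{for all }g\in E,\ g\ge0 .
\end{equation}
In particular $\gamma_k\ge0$. Also $\gamma_k$ is locally integrable, because $X'$ contains the indicators of rectangles.

Fix $R\in\cD_k$ and $\delta>0$. Test \eqref{HB} with the sequence whose only nonzero entry is $g_k=\chi_R/(\gamma_k+\delta)$. We get
\[
|R|\ge c_R|R|\exp\big(-\langle\log(\gamma_k+\delta)\rangle_R\big).
\]
Letting $\delta\downarrow0$ shows that $c_k\le G_k\gamma_k$. By Lemma \ref{lem:basic}(1), $\theta^*_{k,L}f\le G_k(C\gamma_k)$, and so $\size^L_X(f,\theta)\lesssim A\lesssim\|f\|_X$. \qed

\section{Proof of Theorems \ref{general}, \ref{weighted} and \ref{main} - Sufficiency}\label{sec:positive}

\subsection{Proof of Theorem \ref{general}}
For $S\in\cF$ define a function $F_S$ on $(\R^d)^S$ by
\[
\widehat{F_S}(\xi_S):=\prod_{S'\in\cF,\ S'\subseteq S}m_{S'}(\xi_{S'})\prod_{i\in S}\widehat{f_i}(\xi_i).
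\]
We show by induction on $|S|$ that there are $K$ and $L$ such that, for every cutoff $\theta$ on $S$,
\begin{equation}\label{induction}
\size^L_{X_S}(F_S,\theta)\lesssim_\theta\prod_{S'\in\cF,\ S'\subseteq S}\|m_{S'}\|_K\prod_{i\in S}A_i .
\end{equation}
Let $S_1,\dots,S_t$ be the maximal members of $\cF$ strictly contained in $S$, possibly none. They are disjoint because $\cF$ is laminar. With $I:=S\setminus(S_1\cup\dots\cup S_t)$ we thus have
\[
F_S=m_S(D)\Big(F_{S_1}\otimes\dots\otimes F_{S_t}\otimes\bigotimes_{i\in I}f_i\Big).
\]
The sizes of $F_{S_1},\dots,F_{S_t}$ are bounded by the induction hypothesis, and those of the $f_i$ by Proposition \ref{prop:leaf}. We may use a common $L$ for all of them. Repeated use of Proposition \ref{prop:tensor}, which needs no admissibility, bounds all the sizes of the tensor product in $X_S$. Since $X_S$ is admissible, Proposition \ref{prop:mult} then gives \eqref{induction} with larger $K$ and $L$.

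Now let $\theta$ have type $(0,\dots,0)$ and $\theta(0)=1$. Then $\theta(2^{-k}D)F_S\to F_S$ pointwise as $\min_jk_j\to\infty$. By Lemma \ref{lem:basic}(4),
\begin{equation}\label{diag}
\|F_S(\bar x)\|_{X_S}\le\big\|\sup_k\theta^*_{k,L}F_S\big\|_{X_S}\lesssim\size^L_{X_S}(F_S,\theta).
\end{equation}
Finally, $T_m(f_1,\dots,f_n)(x)$ is the product of the functions $F_S(\bar x)$ over the maximal members $S$ of $\cF$, which are disjoint, and of the $f_i(x)$ with $i\notin\bigcup_{S\in\cF}S$. The theorem follows from H\"older's inequality, \eqref{diag} and \eqref{induction}. \qed

\subsection{Proof of Theorem \ref{weighted}}
By H\"older's inequality, \eqref{Ap} implies that $w_S^{p_S}\in A_\infty$ and that $w_i^{-p_i'}\in A_\infty$ for $i\in S$; see \cite[Section 3]{LMV}. By Lemma \ref{lem:adm}(i), the spaces $X_S$ and $X_i'$ are admissible. So Theorem \ref{general} applies with alternative (a). \qed

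\subsection{Sufficiency in Theorem \ref{main}}
Suppose first that $\cF$ is laminar. Condition (A) says that $\vec p_S$ and $\vec p_i{}'$ have finite entries for $i\in S\in\cF$. By Lemma \ref{lem:adm}(ii), Theorem \ref{general} applies with $w_i=1$ and alternative (a).

Now let $N=1$ and let $\cF$ be any family of nonempty subsets of a set $I$. We claim that each $m\in\cM(\cF)$ is a finite sum of symbols from classes $\cM(\mathcal C)$, where $\mathcal C$ is a chain of subsets of $I$, each containing a member of $\cF$. If $\cF$ is empty, take $\mathcal C$ empty. Otherwise write $1=\sum_{i\in I}\varphi_i(\xi_I)$, where $\varphi_i$ is smooth away from $0$, homogeneous of degree $0$, and supported where $|\xi_i|\gtrsim|\xi_I|$. On this support $|\xi_S|\simeq|\xi_I|$ for every $S\ni i$. Hence
\[
\varphi_i\prod_{S\in\cF,\ S\ni i}m_S\in\cM(I),
\]
with the corresponding bounds on the norms \eqref{symbol}. The remaining factors involve only subsets of $I\setminus\{i\}$, so the claim follows by induction on $|I|$.

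Take $I=\bigcup_{S\in\cF}S$. The chains $\mathcal C$ are laminar and inherit condition (A) from $\cF$, so the first case applies. \qed

\section{Proof of Theorem \ref{counter}}\label{sec:counter}
After relabeling, there are $S,S'\in\cF$ with $1\in S\setminus S'$, $2\in S\cap S'$ and $3\in S'\setminus S$. All factors other than $m_S$ and $m_{S'}$ are taken equal to $1$. Let $s$ and $t$ be the first coordinates of $x^1$ and $x^2$.

The function $f_2$ will be bounded, and will contain $L$ blocks of amplitude about $L^{-1/2}$ which oscillate like $e(\lambda_l(s+t))$. The symbol $m_S$ reads $l$ from the $t$-frequency of $f_2$, reads the position $s$ from the frequency of $f_1$, and cancels $e(\lambda_ls)$. In the same way $m_{S'}$ cancels $e(\lambda_lt)$. The blocks then add up to about $L^{1/2}$.

\subsection{The Functions}
Let $\lambda_l:=8^l$. For each integer $L\ge1$ put $Q_L:=4L\lambda_L^2$. Choose powers of $8$, denoted $\Lambda_{L,J}$ for $L\ge1$ and $1\le J\le Q_L$, which are all distinct and satisfy $\Lambda_{L,J}\ge100Q_L$. Fix $L$ and abbreviate $Q=Q_L$, $\Lambda_J=\Lambda_{L,J}$.

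Consider the Riesz products $P_l(s):=\prod_{a=1}^l\big(1+\mathrm iL^{-1/2}\cos2\pi\lambda_as\big)$, $0\le l\le L$. They satisfy $|P_l|\le(1+1/L)^{L/2}<2$ and
\begin{equation}\label{riesz}
P_L(s)=1+\frac{\mathrm i}{2\sqrt L}\sum_{l=1}^L\big(e(\lambda_ls)+e(-\lambda_ls)\big)P_{l-1}(s).
\end{equation}
The frequencies of $P_{l-1}$ lie in $[-\lambda_l/7,\lambda_l/7]$. In particular, each $P_l$ has mean $1$.

For $1\le J\le Q$ define the normalized Fej\'er kernels
\[
\kappa_J(s):=\frac{\sin^2\pi Q(s-J/Q)}{Q^2\sin^2\pi(s-J/Q)}=\frac1Q\sum_{|a|<Q}\Big(1-\frac{|a|}Q\Big)e\big(a(s-J/Q)\big).
\]
They are nonnegative and $\sum_J\kappa_J=1$. Put
\[
U(s):=\sum_{J=1}^Q\kappa_J(s)e(\Lambda_Js),\qquad U_l(s):=\sum_{J=1}^Qe(-\lambda_lJ/Q)\,\kappa_J(s)e(\Lambda_Js),
\]
so that $|U|,|U_l|\le1$. By the Cauchy-Schwarz inequality and the bound $|e(\lambda_lz)-1|\le2\lambda_l|\sin\pi z|$, we have for $l\le L$
\begin{equation}\label{approx}
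|e(\lambda_ls)U_l(s)-U(s)|\le\Big(\sum_J\kappa_J(s)\big|e(\lambda_l(s-J/Q))-1\big|^2\Big)^{1/2}\le2\lambda_LQ^{-1/2}=L^{-1/2}.
\end{equation}

Fix a Schwartz function $\eta$ on $\R^d$ with $\supp\widehat\eta\subseteq\{|\xi|\le\frac1{2n}\}$ and $|\eta|\ge1$ on $[0,1]^d$. Let
\[
f_1:=U(s)\,\eta,\qquad f_2:=P_L(s+t)\,\eta,\qquad f_3:=U(t)\,\eta,\qquad f_i:=\eta\quad(i>3).
\]
Since $|f_i|\le2|\eta|$, every mixed norm of every $f_i$ is bounded independently of $L$.

\subsection{The Symbols}
For $i\in S$ let $v^j_{S,i}\in(\R^{d_j})^S$ have the first basis vector in position $i$ and zeros elsewhere. Let $\Psi^j_{S,i}$ be a smooth function which equals $1$ within distance $1/4$ of $v^j_{S,i}$ and vanishes beyond distance $1/2$. Use the same notation for $S'$, and define
\begin{align*}
m_S(\xi_S)&:=\sum_{L\ge1}\sum_{J=1}^{Q_L}\sum_{l=1}^Le(-\lambda_lJ/Q_L)\,\Psi^1_{S,1}\big(\xi_S^1/\Lambda_{L,J}\big)\,\Psi^2_{S,2}\big(\xi_S^2/\lambda_l\big),\\
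m_{S'}(\xi_{S'})&:=\sum_{L\ge1}\sum_{J=1}^{Q_L}\sum_{l=1}^Le(-\lambda_lJ/Q_L)\,\Psi^1_{S',2}\big(\xi_{S'}^1/\lambda_l\big)\,\Psi^2_{S',3}\big(\xi_{S'}^2/\Lambda_{L,J}\big).
\end{align*}
Dilates of these bumps by distinct powers of $8$ are supported in disjoint annuli. So the terms of each sum have disjoint supports, and $m_S\in\cM(S)$, $m_{S'}\in\cM(S')$. The symbols do not depend on the value of $L$ fixed above.

\subsection{The Lower Bound}
Consider the $J$-th term of $f_1$, the $J'$-th term of $f_3$, and one term of $f_2$ from \eqref{riesz}. On the product of their Fourier supports, the factors $\eta$ move each of $\xi^j_S$ and $\xi^j_{S'}$ by at most $1/2$. Hence
\[
|\xi_S^1-\Lambda_Jv^1_{S,1}|\le Q+2\lambda_L+\tfrac12\le\Lambda_J/4,\qquad\text{and likewise}\qquad|\xi_{S'}^2-\Lambda_{J'}v^2_{S',3}|\le\Lambda_{J'}/4 .
\]
Since $3\notin S$ and $1\notin S'$, the vectors $\xi_S^2$ and $\xi_{S'}^1$ lie within $1/2$ of $a\,v^2_{S,2}$ and $a\,v^1_{S',2}$, where $a$ is a frequency of the chosen term of \eqref{riesz}. Note that $\lambda_l/7+1/2<\lambda_l/4$. Therefore $\Psi^2_{S,2}(\xi^2_S/\lambda_l)$ and $\Psi^1_{S',2}(\xi^1_{S'}/\lambda_l)$ equal $1$ for the term containing $e(\lambda_l\,\cdot)P_{l-1}$, and they vanish for all other terms.

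Thus $m=m_Sm_{S'}$ is constant on each such product of supports, with value $e(-\lambda_l(J+J')/Q)$ or $0$. We obtain the exact formula
\[
T_m(f_1,\dots,f_n)=\eta^n\,\frac{\mathrm i}{2\sqrt L}\sum_{l=1}^Le(\lambda_ls)U_l(s)\;e(\lambda_lt)U_l(t)\;P_{l-1}(s+t).
\]
Let $\overline P:=\frac1L\sum_{l=1}^LP_{l-1}$ denote the average of the Riesz products, and let $W(s,t):=U(s)U(t)\overline P(s+t)$. By \eqref{approx},
\begin{equation}\label{lower}
|T_m(f_1,\dots,f_n)|\ge|\eta|^n\Big(\frac{\sqrt L}2|W(s,t)|-2\Big).
\end{equation}

It remains to see that $W$ is not small. The function $\sum_J\kappa_J^2$ has period $1/Q$, and the cross terms in $|U|^2$ have frequencies of modulus at least $|\Lambda_J-\Lambda_{J'}|-2Q\ge Q$. So $|U|^2$ has no frequency $a$ with $0<|a|<Q$. Its mean is
\[
\int_0^1|U|^2=\frac1Q\sum_{|a|<Q}\Big(1-\frac{|a|}Q\Big)^2\ge\frac12 .
\]
The polynomial $\overline P$ has mean $1$ and degree less than $Q$. Consequently
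\[
\int_0^1\!\!\int_0^1|W|\,ds\,dt\ge\Big|\int_0^1\!\!\int_0^1|U(s)|^2|U(t)|^2\,\overline P(s+t)\,ds\,dt\Big|=\Big(\int_0^1|U|^2\Big)^2\ge\frac14 .
\]
As $|W|\le2$, we have $|W|\ge1/8$ on a subset of $[0,1]^2$ of measure at least $1/16$. Let $r_0:=\min(1,r^1,\dots,r^N)$. By H\"older's inequality on the unit cube and \eqref{lower},
\[
\|T_m(f_1,\dots,f_n)\|_{\vec r}\ge\|T_m(f_1,\dots,f_n)\|_{L^{r_0}([0,1]^d)}\ge16^{-1/r_0}\Big(\frac{\sqrt L}{16}-2\Big).
\]
This tends to infinity with $L$, while the norms of the inputs stay bounded. \qed

\section{Proof of Theorem \ref{main} - Necessity}\label{sec:necessity}
Condition (B) is necessary by Theorem \ref{counter}. To prove (A), fix $S\in\cF$, $i\in S$ and $j\in[N]$. Take $m=\xi^j_{i,1}/|\xi^j_S|$, where $\xi^j_{i,1}$ is the first coordinate of $\xi_i^j$. This is the symbol of a Riesz transform on $(\R^{d_j})^S$. By testing \eqref{holder} on tensor products we may assume that $N=1$, and we drop the index $j$. By taking the supremum over the inputs $f_l$ with $l\notin S$, and using the converse of H\"older's inequality, we may also assume that $S=[n]$.

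Let all $f_l\in C_c^\infty$ be nonnegative, with $f_i$ supported in the half-space $\{y_1<0\}$. For $x_1>0$, the kernel formula for the Riesz transform shows that $|T_m(f_1,\dots,f_n)(x)|$ is a constant multiple of
\[
H(x):=\int_{(\R^d)^n}\frac{x_1-y_{i,1}}{|\bar x-y|^{nd+1}}\prod_{l=1}^nf_l(y_l)\,dy .
\]
The integrand is nonnegative. By monotone convergence, the inequality
\begin{equation}\label{positive}
\|H\|_{L^{r}(\{x_1>0\})}\lesssim\prod_l\|f_l\|_{p_l}
\end{equation}
extends to all lower semicontinuous $f_l\ge0$ such that $f_i$ vanishes outside $\{y_1<0\}$.

Suppose that all $p_l$ are infinite. Take $f_i=\chi_{\{y_1<0\}}$ and $f_l=1$ for $l\ne i$. Then $H=\infty$, contradicting \eqref{positive}.

Suppose that $p_i=1$. Take $f_i=\chi_{\{|y|<1,\ y_1<0\}}$ and $f_l(y)=|y|^{-d/p_l}\chi_{\{1<|y|<A\}}$ for $l\ne i$. Let $4<|x|<A$ and $x_1>|x|/2$. Restricting the integral to $|x|/2<|y_l|<|x|$ for $l\ne i$ gives $H(x)\gtrsim|x|^{-d/r}$. Then \eqref{positive} implies $(\log A)^{1/r}\lesssim(\log A)^{1/r-1}$ for large $A$, which is false. \qed

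\section{Appendix I - Proof of Lemma \ref{lem:partial}}
The case $P=\emptyset$ is trivial. By Lemma \ref{lem:prec}(1), it suffices to prove the inequality in $L^1(v)$ for $v\in A_q$. Freezing the variables outside $P$, we may assume that $P=[N]$. By Fatou's lemma we may assume that only finitely many $h_l$ are nonzero.

Choose smooth functions $\psi^j$ of mean zero, supported in the unit ball, with $\widehat{\psi^j}\ne0$ on $\Gamma_j$. The Laplacian of a sufficiently narrow nonnegative bump will do. Write $\psi_l$ for $\psi_l^{[N]}$.

\subsection{An Estimate in $L^q(v)$}
We first show that for functions $u_l$, of which finitely many are nonzero,
\begin{equation}\label{cotlar}
\Big\|\sup_k\Big|\sum_{l\le k}\psi_l*u_l\Big|\Big\|_{L^q(v)}\lesssim\Big\|\Big(\sum_l|u_l|^2\Big)^{1/2}\Big\|_{L^q(v)}.
\end{equation}
Take $\phi^j\in C_c^\infty(\R^{d_j})$ with integral $1$. For $k,l\in\Z$ define $\varepsilon^j_{k,l}$ by
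\[
\chi_{\{l\le k\}}\psi^j_l=\phi^j_k*\psi^j_l+\varepsilon^j_{k,l}.
\]
The function $\varepsilon^j_{k,l}$ is supported in $\{|z|\lesssim2^{-\min(k,l)}\}$ and is bounded by $C2^{-|k-l|}2^{d_j\min(k,l)}$. For $l\le k$ this follows from the smoothness of $\psi^j$, and for $l>k$ from its mean zero. Take the tensor product of these identities, and let $B$ be the set of parameters in which the first term is chosen. We get
\[
\Big|\sum_{l\le k}\psi_l*u_l\Big|\lesssim\sum_{B\subseteq[N]}\sum_{l_{B^c}}\Big(\prod_{j\notin B}2^{-|k_j-l_j|}\Big)M\Big(\sum_{l_B}\psi^B_l*u_l\Big)
\lesssim\sum_{B\subseteq[N]}\Big(\sum_{l_{B^c}}\Big[M\Big(\sum_{l_B}\psi^B_l*u_l\Big)\Big]^2\Big)^{1/2}.
\]
The right side does not depend on $k$, and \eqref{cotlar} follows from Theorem \ref{classical}(2),(3).

\subsection{Stopping-Time Decomposition}
Choose a Schwartz function $\varphi$ with $\varphi\cdot\bigotimes_j\widehat{\psi^j}=1$ on $\prod_j\Gamma_j$. Then $h_l=\psi_l*g_l$, where $g_l:=\varphi(2^{-l}D)h_l$. For $R\in\cD_l$ put $c_R:=\sup_R|g_l|$, and let $\Sigma:=(\sum_Rc_R^2\chi_R)^{1/2}$. Theorem \ref{classical}(4) gives $c_R\lesssim M_{1/q}h_l$ on $R$. So Theorem \ref{classical}(2) yields
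\[
\|\Sigma\|_{L^1(v)}\lesssim\Big\|\Big(\sum_l|h_l|^2\Big)^{1/2}\Big\|_{L^1(v)},
\]
and we may assume that this is finite. For $t\in\Z$ define
\[
\Omega_t:=\{\Sigma>2^t\},\qquad\widetilde\Omega_t:=\{M\chi_{\Omega_t}>3^{-d}/2\},\qquad
\mathcal R_t:=\big\{R:\ |R\cap\Omega_t|>\tfrac12|R|\ge|R\cap\Omega_{t+1}|\big\}.
\]
Then $v(\widetilde\Omega_t)\lesssim v(\Omega_t)$, and $3R\subseteq\widetilde\Omega_t$ for $R\in\mathcal R_t$. Every dyadic rectangle with $c_R>0$ lies in exactly one $\mathcal R_t$. Hence $\sup_k|\sum_{l\le k}h_l|\le\sum_tH_t$, where
\[
H_t:=\sup_k\Big|\sum_{l\le k}\psi_l*\Big(g_l\sum_{R\in\mathcal R_t\cap\cD_l}\chi_R\Big)\Big|
\]
vanishes outside $\widetilde\Omega_t$. For $R\in\mathcal R_t$ we have $\chi_R\le2M\chi_{R\setminus\Omega_{t+1}}$. By \eqref{cotlar} and Theorem \ref{classical}(2),
\[
\|H_t\|_{L^q(v)}\lesssim\Big\|\Big(\sum_{R\in\mathcal R_t}c_R^2\chi_{R\setminus\Omega_{t+1}}\Big)^{1/2}\Big\|_{L^q(v)}\le2^{t+1}v(\widetilde\Omega_t)^{1/q}.
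\]
H\"older's inequality gives $\|H_t\|_{L^1(v)}\lesssim2^tv(\Omega_t)$. Since $\sum_t2^tv(\Omega_t)\lesssim\|\Sigma\|_{L^1(v)}$, the lemma follows. \qed

\section{Appendix II - Proof of Lemma \ref{lem:adm}}
In both cases the space contains the indicators of rectangles. In case (i), take $\rho=p$ and $\mathcal W=\{w^p\}$.

For (ii), we first note that $M$ is bounded on $L^{\vec s}_{z_1\otimes\dots\otimes z_N}$ whenever $1<s^j<\infty$ and $z_j^{s^j}\in A_{s^j}$. Indeed, apply Theorem \ref{classical}(2) with $q=s^N$ and the weights $v\otimes z_N^{s^N}$, where $v\in A_{s^N}$ depends on the first $N-1$ variables. This shows that the pairs
\[
\big(\|z_NMf\|_{L^{s^N}(dx^N)},\ \|z_Nf\|_{L^{s^N}(dx^N)}\big)
\]
satisfy the hypothesis of Theorem \ref{classical}(1) with $N-1$ parameters. Extrapolate to the exponent $s^{N-1}$ and repeat.

Now let $X=L^{\vec p}_w$. Choose $\rho>0$ so small that $s^j:=p^j/\rho>1$ and $u_j^{p^j}\in A_{s^j}$ for all $j$. Then $\|f\|_X^\rho=\||f|^\rho\|_Y$ with $Y:=L^{\vec s}_{w^\rho}$. Since $u_j^{-\rho(s^j)'}\in A_{(s^j)'}$, the operator $M$ is bounded on $Y'$; let $A$ be its norm. For $h\ge0$ with $\|h\|_{Y'}=1$, Rubio de Francia's algorithm produces the weight
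\[
v_h:=\sum_{t\ge0}(2A)^{-t}M^{(t)}h,
\]
where $M^{(t)}$ is the $t$-th iterate of $M$. It satisfies $h\le v_h$, $\|v_h\|_{Y'}\le2$ and $Mv_h\le2Av_h$, so that $[v_h]_{A_2}\le2A$. By duality,
\[
\|f\|_X^\rho\le\sup_h\int|f|^\rho v_h\le2\|f\|_X^\rho .
\]
Thus the weights $v_h$ form a set $\mathcal W$ as required in Definition \ref{def:adm}. \qed

\end{document}
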